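\documentclass[12pt]{article}
\usepackage{amsthm,amsfonts,amsmath}

\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{quest}[theo]{Question}
\newtheorem{lemma}[theo]{Lemma}

\newcommand\Z{\mathbb{Z}}
\newcommand\Prob{\mathbf{P}}
\newcommand\Ex{\mathbf{E}}
\newcommand\En{\mathcal{E}}
\newcommand\lra{\leftrightarrow}

\title{Almost Sure Transience of Percolation Clusters\\ and of Two Spanning Forests}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On any uniformly transient graph, the infinite clusters of Bernoulli
percolation with $p$ close to $1$ are proved to be almost surely
transient. By the same method, on any transient graph of bounded
degree, so are the components of the union of two independent wired
spanning forests.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be an infinite connected graph with finite degrees
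$d_x$, parallel edges allowed. Regard each edge as a unit resistor and
write $R_G(x,\infty)$ for the effective resistance from $x$ to
infinity. Then $d_xR_G(x,\infty)$ is the expected number of visits to
$x$ of a simple random walk (SRW) started there.

\bigskip
We say that $G$ is {\bf transient} if this resistance is finite, and
{\bf uniformly transient} if it is bounded as a function of $x$.
\bigskip

Let $\omega_p$ be the random subgraph in which each edge is kept
independently with probability $p$. Its components are called
clusters, and $x\lra\infty$ means that the cluster of $x$ is infinite.

\begin{theo}\label{main}
If $G$ is uniformly transient and $p<1$ is close enough to $1$, then
a.s.\ $\omega_p$ has an infinite cluster, and all its infinite
clusters are transient.

More precisely, suppose that $K\ge1$ and $R_G(x,\infty)\le K$ for all
$x$. If $s=32(100K)^6\sqrt{1-p}<1$, then for every $x$
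$$
\Prob(x\lra\infty)\ge 1-s,\qquad
\Ex\big[R_{\omega_p}(x,\infty);\,x\lra\infty\big]\le\frac{R_G(x,\infty)}{1-s}.
$$
\end{theo}

\begin{itemize}

\item Benjamini and Gurel-Gurevich \cite{BG} proved that on any graph
the subgraph $PATH$ traced by a SRW is a.s.\ recurrent (see also
\cite{BGL}). Morris \cite{Mo} proved the same for the trees of the
wired spanning forest. Recurrence is witnessed by a function of small
energy, and a function on $G$ can be restricted to any subgraph.
Transience is witnessed by a flow, which has to be rebuilt around the
missing edges. Our aim is to prove a.s.\ transience theorems of
comparable generality.

\item For $\Z^d$, $d\ge3$, transience of the infinite cluster is due
to Grimmett, Kesten and Zhang \cite{GKZ}, with another proof in
\cite{BPP}. It is known for nonamenable Cayley graphs \cite{BLS} and
for transient wedges in $\Z^3$ \cite{ABBP}. Hutchcroft \cite{Hu},
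building on \cite{DGRSY}, proved it for transient transitive graphs
and $p$ close to $1$. These proofs use the geometry or the symmetry of
the graph. Theorem \ref{main} assumes no symmetry, no isoperimetric
inequality and no bound on the degrees.

\item Under the hypothesis of the theorem, even the existence of an
infinite cluster is a recent result, due to Easo, Severo and Tassion
\cite{EST}. See \cite{Ba,HST} for further progress on existence. To
our knowledge, the transience and the resistance bound are new.

\item Tessera and Tointon \cite{TT} showed that on transient
transitive graphs the probability of never returning is bounded below
by a universal constant. So one value of $p<1$ works in theorem
\ref{main} for all these graphs at once.

\item Transience alone is not enough. Replace each edge at level $n$
of the binary tree by a path of length $n$. The result is transient,
and has no infinite cluster for any $p<1$. Nor can we allow every
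supercritical $p$. Attach to each vertex of $\Z^2$ a binary tree whose
edges are replaced by paths of length $2$. This graph is uniformly
transient, but its infinite cluster is recurrent for
$1/2<p<1/\sqrt2$.

\item The proof compares $\omega_p$ with a uniform spanning tree to
which independent edges have been added. For background on electrical
networks and spanning trees see \cite{LP}.

\end{itemize}

The same comparison shows that the recurrence theorems of
\cite{BG,Mo} are close to failing. Let $F$ and $F'$ be wired spanning
forests of $G$, and let $F'_\epsilon$ be obtained by keeping each edge
of $F'$ independently with probability $\epsilon$. We take $F$
independent of $F'_\epsilon$ and of $\omega_\epsilon$.

\begin{theo}\label{forests}
Let $G$ be any transient graph and $0<\epsilon\le1$. For every $x$,
$$\Ex R_{F\cup\omega_\epsilon}(x,\infty)\le \frac1\epsilon R_G(x,\infty).$$
If the degrees of $G$ are at most $d$, then also
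$$\Ex R_{F\cup F'_\epsilon}(x,\infty)\le \frac{4d^2}\epsilon R_G(x,\infty).$$
In particular, a.s.\ every component of these unions is transient.
\end{theo}

Archer, Nachmias, Shalev and Tang proved transience of
$F\cup F'_\epsilon$ on $\Z^d$, $d\ge 3$, and conjectured it for all
transient transitive graphs \cite[Conjecture 1.3]{ANST}. Theorem
\ref{forests} proves their conjecture, without transitivity. The
degree bound is needed: on the line-graphs of \cite{BG}, where $i$ and
$i+1$ are joined by many parallel edges, each forest uses only one
edge between $i$ and $i+1$.

Recall that $F$ is generated by Wilson's algorithm \cite{Wi,BLPS}.
Enumerate the vertices, run a SRW from the $i$th vertex until it hits
the forest built so far (forever, if it never does), and add its loop
erasure to the forest. Let $PATH_i$ be the path of the $i$th walk,
loops included. Any finite union of these paths is recurrent
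\cite{BG}, and so is every tree in the union of all their loop
erasures \cite{Mo}.

\begin{cor}\label{paths}
If $G$ is transient and has bounded degree, then a.s.\ every component
of $\bigcup_i PATH_i$ is transient.
\end{cor}

\begin{quest}
Delete the edges of a single SRW path from a transient graph. Is there
a.s.\ a transient component in what remains?
\end{quest}

Theorem \ref{forests} is proved in the next section. Section
\ref{sec removable} treats percolation on a set of edges whose removal
cannot disconnect the graph, and section \ref{sec general} reduces
theorem \ref{main} to that case.

\section{Proof of Theorem \ref{forests}}

We start with the forests, where the main idea appears in its simplest
form.

Most of the work is on finite graphs. Let $V_1\subset V_2\subset\cdots$
be finite sets exhausting $V$. Let $G_n$ be obtained by identifying
$V\setminus V_n$ to one vertex $\partial$ and discarding loops. For any
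subgraph $H$ of $G$, the resistances $R_H(x,V\setminus V_n)$ increase
to $R_H(x,\infty)$. The forest $F$ is the weak limit of the uniform
spanning trees of $G_n$.

For a finite connected network $N$ with conductances $c_e$, let
$\tau(N)$ be the sum of $\prod_{e\in T}c_e$ over its spanning trees.
The random spanning tree $T$ of $N$ is chosen with probability
proportional to this product. Let $N/ab$ be $N$ with $a$ and $b$
identified, and let $R_N(e)$ be the resistance between the endpoints
of $e$. Kirchhoff's formulas \cite[Chapter 4]{LP} state that
\begin{equation}\label{kirchhoff}
R_N(a,b)=\frac{\tau(N/ab)}{\tau(N)},\qquad \Prob(e\in T)=c_eR_N(e).
\end{equation}
For a graph $H$ put $\En_H(f)=\sum_{\{x,y\}\in H}(f(x)-f(y))^2$. By
Dirichlet's principle, $1/R_H(a,b)$ is the minimum of $\En_H(f)$ over
functions with $f(a)=1$ and $f(b)=0$.

A Bernoulli($\delta$) set contains each element independently with
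probability $\delta$. One random set is \emph{dominated} by another if
they can be coupled so that the first is contained in the second. We
use the standard fact that if each $e$ belongs to a random set with
conditional probability at most $x_e$, given the status of all other
elements, then the set is dominated by the one with independent
elements and probabilities $x_e$. The same holds with the inequalities
reversed.

The first lemma is the source of all our resistance bounds. It is a
graph form of a known formula for volume sampling in linear algebra
\cite{AB,DW}.

\begin{lemma}\label{sprinkle}
Let $T$ be a uniform spanning tree of a finite connected graph $G$,
and let $\eta$ be an independent Bernoulli($\delta$) set of edges,
$\delta>0$. Then for all $a\ne b$
$$\Ex R_{T\cup\eta}(a,b)\le R_G(a,b)/\delta.$$
\end{lemma}

\begin{proof}
Suppose $G$ has $n$ vertices and $m$ edges. If $H$ is a connected
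spanning subgraph with $|H|$ edges, then
$$
\Prob(T\cup\eta=H)=\frac{\tau(H)}{\tau(G)}\,\delta^{|H|-n+1}(1-\delta)^{m-|H|}
=\frac{\tau(H)\,\Prob(\eta=H)}{\delta^{n-1}\tau(G)}.
$$
Multiply by $R_H(a,b)=\tau(H/ab)/\tau(H)$ and sum over $H$. A spanning
tree of $G/ab$ has $n-2$ edges, so
$$
\Ex R_{T\cup\eta}(a,b)\le\frac{\Ex\,\tau(\eta/ab)}{\delta^{n-1}\tau(G)}
=\frac{\delta^{n-2}\tau(G/ab)}{\delta^{n-1}\tau(G)}=\frac{R_G(a,b)}{\delta}.
$$
\end{proof}

A second tree has no cycles, so it does not dominate $\eta$. It does
dominate the average energy of $\eta$, and this will suffice.

\begin{lemma}\label{second tree}
Let $G$ be a finite connected graph in which every vertex other than
$\partial$ has degree at most $d$, where $d\ge2$. Let $T'$ be a
uniform spanning tree and $T'_\epsilon$ a Bernoulli($\epsilon$) subset
of it. Put $\delta=\epsilon/(2d^2)$. There is a coupling with a
Bernoulli($\delta$) set of edges $\eta$ such that, for all $f$,
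$$\Ex\big[\En_\eta(f)\mid T',T'_\epsilon\big]\le\En_{T'_\epsilon}(f).$$
\end{lemma}

\begin{proof}
Let $U_e$ be independent uniform variables on $[0,1]$, independent of
$T'$, and take $T'_\epsilon=\{e\in T':U_e\le\epsilon\}$. We grow a set
of \emph{reached} vertices, starting from $\{\partial\}$.

If some untested edge joins a reached vertex to an unreached one, test
the first such edge $e$, as follows. Let $p_e$ be the conditional
probability that $e\in T'$, given what has been revealed so far.
Reveal $U_e$. If $U_e\le\delta/p_e$, and only then, reveal whether
$e\in T'$. If $e$ is revealed to be in $T'$, put it in $\eta$ and
declare its other endpoint reached. If there is no edge to test,
declare the first unreached vertex reached. Once all vertices are
reached, put each untested edge in $\eta$ with probability $\delta$,
using new independent coins.

At each test, $T'$ is conditionally a uniform spanning tree of the
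graph obtained by contracting the edges known to be present and
deleting those known to be absent. No contracted edge meets the
unreached endpoint of $e$, so its degree is still at most $d$. By
(\ref{kirchhoff}), $p_e\ge1/d$, and hence
$\delta/p_e\le\epsilon/(2d)$. Thus every edge enters $\eta$ with
conditional probability exactly $\delta$, and $\eta$ has the required
law.

A vertex is reached without a test only when all edges leaving the
reached set have been tested. Therefore the endpoints of an untested
edge are joined by a path of tested edges of $\eta$. This path lies in
$T'$, so the untested edge does not.

Now condition on $T'$ and $T'_\epsilon$. The variables $U_g$,
$g\in T'_\epsilon$, are independent and uniform on $[0,\epsilon]$. An
edge $e\in T'$ can be in $\eta$ only if $e\in T'_\epsilon$, and then
with probability at most $1/(2d)$. For $e\notin T'$, let $P_e$ be the
path in $T'$ joining its endpoints, and let $\ell$ be its length. Then
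$e$ can be in $\eta$ only if $P_e\subset T'_\epsilon$, and then with
probability at most $\delta(2d)^{-\ell}$. By Cauchy--Schwarz, the
energy of $f$ on $e$ is at most $\ell\,\En_{P_e}(f)$.

Fix $g\in T'$. If $P_e$ has length $\ell$ and contains $g$, then one
endpoint of $e$ lies in the component of $T'-g$ that avoids
$\partial$, within distance $\ell-1$ of $g$. There are at most
$d^{\ell-1}$ such vertices, hence at most $d^\ell$ such edges $e$.
Altogether,
$$
\Ex\big[\En_\eta(f)\mid T',T'_\epsilon\big]\le
\Big(\frac1{2d}+\delta\sum_{\ell\ge1}\ell\,2^{-\ell}\Big)\En_{T'_\epsilon}(f)
\le\En_{T'_\epsilon}(f).
$$
\end{proof}

\begin{proof}[Proof of theorem \ref{forests}]
On $G_n$, take the coupling of lemma \ref{second tree} and an
independent uniform spanning tree $T$. Let $H=T\cup T'_\epsilon$, and
let $f$ be the voltage on $H$ with $f(x)=1$ and $f(\partial)=0$. As in
\cite{BG,BGL}, we average the energy of this one function over a
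random graph. Conditioning on $\mathcal F=\sigma(T,T',T'_\epsilon)$,
$$
\Ex\Big[\frac1{R_{T\cup\eta}(x,\partial)}\Bigm|\mathcal F\Big]
\le\En_T(f)+\En_{T'_\epsilon}(f)\le\frac2{R_H(x,\partial)}.
$$
By Jensen's inequality,
$R_H(x,\partial)\le2\Ex[R_{T\cup\eta}(x,\partial)\mid\mathcal F]$.
Lemma \ref{sprinkle} now gives
$\Ex R_H(x,\partial)\le4d^2R_G(x,\infty)/\epsilon$.

If $x\in V_k$ and $k\le n$, then
$R_H(x,V\setminus V_k)\le R_H(x,\partial)$, and the left side depends
only on the finitely many edges meeting $V_k$. Let $n\to\infty$ and
then $k\to\infty$ to obtain the second inequality of the theorem. The
first follows from lemma \ref{sprinkle} by taking the same limits.
\end{proof}

\begin{proof}[Proof of corollary \ref{paths}]
Run Wilson's algorithm on $G_n$ with root $\partial$, in its cycle
popping form \cite[Section 4.1]{LP}. The steps of the walks are the
arrows of the popped cycles and of the final tree $T$. Every possible
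collection of popped cycles can occur with every tree, and the
probability of the pair is the product of the transition probabilities
of all its arrows.

Let $\eta$ be the set of edges $e=\{x,y\}$ for which the cycle
$x\to y\to x$ along $e$ is popped. Suppose that $e\notin\eta$ and $e$
does not meet $\partial$. Appending this cycle after all the others is
an injective operation. It multiplies the probability by
$1/(d_xd_y)$, keeps $T$, and changes $\eta$ only at $e$. So, given $T$
and the rest of $\eta$, the edge $e$ is in $\eta$ with probability at
least $\epsilon=1/(1+d^2)$, where $d$ bounds the degrees.

A fixed edge can be crossed only before both its endpoints are in the
forest, hence only by a fixed finite number of the walks. These
stopped walks converge locally as $n\to\infty$, as in the proof of
\cite[Theorem 5.1]{BLPS}. Thus $\bigcup_iPATH_i$ dominates
$F\cup\omega_\epsilon$, and theorem \ref{forests} applies.
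\end{proof}

\section{Proof of Theorem \ref{main} for removable sets of edges}
\label{sec removable}

From here until the last paragraph of the proof, $G$ is a finite
connected graph with a vertex $\partial$ such that
$R_G(x,\partial)\le K$ for all $x$. Put
$$\gamma=(100K)^{-2}.$$
Call a set of edges $S$ \emph{removable} if $G-S$ is connected. In
this section only edges of a fixed removable set may be deleted.

\begin{theo}\label{special}
Let $B$ be removable, let $0\le s<1$, and let $Z$ be a
Bernoulli($\gamma s$) subset of $B$. Then for all $a\ne b$
$$\Ex R_{G-Z}(a,b)\le R_G(a,b)/(1-s).$$
\end{theo}

The plan is to place a uniform spanning tree inside $G-Z$. The
hypothesis on $G$ enters only through the next lemma, which is close
in spirit to the random walk estimate of \cite{EST}.

\begin{lemma}\label{cut}
Let $S$ be removable, and let $W$ consist of $\partial$ and the
endpoints of the edges of $S$. For every partition of $W$ into
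nonempty sets $W_0,W_1$, the effective conductance between $W_0$ and
$W_1$ in $G-S$ is at least $\kappa=1/(9K)$.
\end{lemma}

\begin{proof}
Let $v$ be the voltage on $G-S$ which equals $i$ on $W_i$. The
conductance is $C=\En_{G-S}(v)$. The function $f=\min(v,1-v)$ vanishes
on $W$, so $\En_G(f)=\En_{G-S}(f)\le C$. Since $f(\partial)=0$,
Dirichlet's principle in $G$ gives $f(x)^2\le KC$ for all $x$. As
$G-S$ is connected, it has an edge $\{x,y\}$ with
$v(x)\le1/2\le v(y)$. Hence
$$1=f(x)+(v(y)-v(x))+f(y)\le2\sqrt{KC}+\sqrt C\le3\sqrt{KC}.$$
\end{proof}

\begin{lemma}\label{avoid}
If $T$ is a uniform spanning tree of $G$ and $S$ is removable, then
$$\Prob(T\cap S=\emptyset)\ge\gamma^{|S|}.$$
\end{lemma}

\begin{proof}
Let $k=|S|\ge1$, so that $|W|\le2k+1$. Let $N$ be the network on $W$
obtained from $G-S$ by eliminating all other vertices, that is, by
taking the Schur complement of the Laplacian. The total conductance
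across a cut $(W_0,W_1)$ of $N$ is the effective conductance between
these sets in $G-S$, so it is at least $\kappa$. The Laplacians of $G$
and $G-S$ differ only in entries indexed by $W\times W$. By the
matrix-tree theorem,
$$\frac1{\Prob(T\cap S=\emptyset)}=\frac{\tau(G)}{\tau(G-S)}=\frac{\tau(N+S)}{\tau(N)}.$$

We claim that for any network $N$ on $j+1$ vertices whose cuts all
have conductance at least $\kappa$, and any set $S$ of at most $k$
additional unit edges,
\begin{equation}\label{product}
\frac{\tau(N+S)}{\tau(N)}\le\prod_{i=1}^jM_i,\qquad
M_i=2\Big(1+\frac{2k}{\kappa i}\Big).
\end{equation}
This is clear for $j=0$. For $j\ge1$, discard loops. Let
$\pi(x)\ge\kappa$ be the total conductance at $x$ in $N$, and let
$m(x)$ be the number of edges of $S$ at $x$, so that
$\sum_xm(x)\le2k$. In $N+S$, the resistance from $x$ to any other
vertex is at least $1/(\pi(x)+m(x))$. Using convexity,
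$$
\sum_{e\in N}c_eR_{N+S}(e)\ge\frac12\sum_x\frac{\pi(x)}{\pi(x)+m(x)}
\ge\frac12\sum_x\frac{\kappa}{\kappa+m(x)}\ge\frac{j+1}{M_{j+1}}\ge\frac j{M_j}.
$$
On the other hand, $\sum_{e\in N}c_eR_N(e)=j$ by (\ref{kirchhoff}). So
some edge $\{a,b\}$ of $N$ satisfies $R_N(a,b)\le M_jR_{N+S}(a,b)$. By
(\ref{kirchhoff}) again,
$$
\frac{\tau(N+S)}{\tau(N)}=\frac{R_N(a,b)}{R_{N+S}(a,b)}\cdot
\frac{\tau((N+S)/ab)}{\tau(N/ab)}.
$$
Every cut of $N/ab$ is a cut of $N$, so (\ref{product}) follows by
induction.

In our case $j\le2k$, and $1\le M_i\le8k/(\kappa i)$ for $i\le2k$. The
product is therefore at most
$(8k/\kappa)^{2k}/(2k)!\le(36\mathrm{e}K)^{2k}\le\gamma^{-k}$.
\end{proof}

Next we turn this bound into a coupling. One cannot simply reveal the
edges in turn, since the conditional probability that the tree avoids
the next edge may be tiny. Instead we allow a fraction of an edge to
be revealed. This device is modeled on rate splitting in information
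theory \cite{RU}. Lyons and Steif \cite{LS} proved a domination
criterion of the same kind for stationary determinantal processes on
$\Z^d$.

\begin{lemma}\label{domination}
Let $T$ be the random spanning tree of a finite connected network $N$.
Let $B$ be a set of edges and let $q_e\in(0,1]$ for $e\in B$. Suppose
that
\begin{equation}\label{hall}
\Prob(T\cap S=\emptyset)\ge\prod_{e\in S}q_e\qquad\text{for all }S\subset B.
\end{equation}
Then $B\setminus T$ dominates the random set which contains each
$e\in B$ independently with probability $q_e$.
\end{lemma}

\begin{proof}
By a theorem of Feder and Mihail \cite{FM} (see
\cite[Theorem 4.6]{LP}), if an edge is neither a loop nor a bridge,
then the random spanning tree after contracting it is dominated by the
random spanning tree after deleting it. Suppose that $N-S$ is
connected, and let $T^S$ be its random spanning tree, independent of
$T$. Condition on $T\cap S$ and apply the theorem to the edges of
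$T\cap S$ one by one. We find that
\begin{equation}\label{split}
T\ \text{ is dominated by }\ (T\cap S)\cup T^S.
\end{equation}

We use induction on $|B|$, the case $B=\emptyset$ being trivial.
Suppose first that equality holds in (\ref{hall}) for some $S$ other
than $\emptyset$ and $B$. For $A\subset B\setminus S$ we have
$$
\Prob(T^S\cap A=\emptyset)=
\frac{\Prob(T\cap(S\cup A)=\emptyset)}{\Prob(T\cap S=\emptyset)}\ge\prod_{e\in A}q_e.
$$
So the induction hypothesis applies both to $S$ in $N$ and to
$B\setminus S$ in $N-S$. The conclusion follows from (\ref{split}).

In general, fix $g\in B$. For $\lambda\in[0,1]$, let $N_\lambda$ be
$N$ with $c_g$ replaced by $\lambda c_g$, and let $T_\lambda$ be its
random spanning tree. Put
$$r_\lambda=\tau(N_\lambda)/\tau(N)\ge r_0=\Prob(g\notin T)\ge q_g.$$
Define $q^\lambda_g=q_g/r_\lambda$, and $q^\lambda_e=q_e$ for $e\ne g$.
If $g\in S$ then
$\Prob(T_\lambda\cap S=\emptyset)=\Prob(T\cap S=\emptyset)/r_\lambda$,
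so for such sets (\ref{hall}) holds for $(N_\lambda,q^\lambda)$ at
every $\lambda$. The remaining inequalities hold at $\lambda=1$, and
their left sides are continuous in $\lambda$. Choose the smallest
$\lambda$ at which they all hold.

The conclusion of the lemma is true for $(N_\lambda,q^\lambda)$.
Indeed, if $\lambda=0$, then $g\notin T_0$ and we apply the induction
hypothesis to $B\setminus\{g\}$. If $\lambda>0$, then equality holds
for some nonempty $S$ with $g\notin S$, and this case was treated
above.

If $\lambda=1$ we are done. Otherwise, split $g$ into two parallel
edges with conductances $\lambda c_g$ and $(1-\lambda)c_g$. The tree
avoids the second with probability $r_\lambda$. Apply (\ref{split})
with $S$ consisting of this second edge. It shows that $B\setminus T$
dominates the set obtained from $B\setminus T_\lambda$ by discarding
$g$ independently with probability $1-r_\lambda$. Since
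$r_\lambda q_g^\lambda=q_g$, the lemma follows.
\end{proof}

\begin{proof}[Proof of theorem \ref{special}]
Every subset of $B$ is removable. By lemmas \ref{avoid} and
\ref{domination}, $B\setminus T$ dominates a Bernoulli($\gamma$)
subset of $B$. If $\eta$ is an independent Bernoulli($1-s$) set of
edges, then $B\setminus(T\cup\eta)$ dominates $Z$. So there is a
coupling with $T\cup\eta\subset G-Z$. Rayleigh's monotonicity law and
lemma \ref{sprinkle} finish the proof.
\end{proof}

\section{Proof of Theorem \ref{main} in general}
\label{sec general}

Percolation cuts off finite pieces of the graph, so the set of deleted
edges is usually not removable. We shall hide the part of it that
affects resistances inside a random removable set, and apply theorem
\ref{special} conditionally on that set.

A \emph{bond} is a minimal set of edges which is not removable.
Equivalently, it is the set of edges between the two parts of a
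partition of the vertices into two connected sets. Exponential bounds
on the number of bonds are due to \cite{EST}. Here they follow at once
from lemma \ref{avoid}.

\begin{lemma}\label{bonds}
For every edge $e$, the bonds $\Pi$ containing $e$ satisfy
$\sum\gamma^{|\Pi|-1}\le1$. For every vertex $x\ne\partial$, the bonds
separating $x$ from $\partial$ satisfy $\sum\gamma^{|\Pi|}\le1$.
\end{lemma}

\begin{proof}
The set $\Pi\setminus\{e\}$ is removable, so $T$ avoids it with
probability at least $\gamma^{|\Pi|-1}$. On this event $e\in T$, and
$\Pi$ is the set of edges joining the two components of $T-e$. Hence
these events are disjoint for different $\Pi$. For the second claim,
add an edge from $x$ to $\partial$, which increases no resistance, and
apply the first claim to that edge.
\end{proof}

Let $X$ be a set of edges. Say that two bonds contained in $X$ are
equivalent if they are linked by a chain of bonds contained in $X$, in
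which consecutive bonds share an edge. The union of an equivalence
class is called a \emph{knot of $X$}. The knots of $X$ are disjoint,
and every bond contained in $X$ lies in one of them. A \emph{knot} is
a set which is a knot of some $X$, and hence of itself.

\begin{lemma}\label{knots}
A given edge $e$ lies in at most $(2\gamma^{-2})^n$ knots of size $n$.
\end{lemma}

\begin{proof}
Let $A$ be such a knot. Contract all edges outside $A$, obtaining a
connected graph $Q$ with edge set $A$. Its bonds are the bonds of $G$
contained in $A$. Each edge of $Q$ lies in a bond, so $Q$ has no
loops.

For every vertex $v$, the graph $Q-v$ is connected. Indeed, each edge
meets exactly one component of $Q-v$. The side of a bond that avoids
$v$ is connected, so all edges of that bond meet the same component.
As all bonds in $A$ are equivalent, there is only one component. It
follows that the \emph{star} of $v$, the set of edges meeting $v$, is
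a bond.

We encode $A$ by a sequence $\Pi_0,\dots,\Pi_n$. Let $\Pi_0$ be the
star of an endpoint of $e$. Number the edges $e_1,e_2,\dots$ as they
first appear in the sequence, breaking ties by a fixed order on $E$.
For $i\ge1$, let $\Pi_i$ be the star of the endpoint of $e_i$ that has
not yet been used, or $\emptyset$ if both have been used. Since $Q$ is
connected, $e_i$ is determined by $\Pi_0,\dots,\Pi_{i-1}$ for each
$i\le n$, and every vertex is used exactly once. Thus
$A=\bigcup\Pi_i$ and $\prod\gamma^{|\Pi_i|}=\gamma^{2n}$.

The first term is a bond containing $e$. Each later term is empty, or
is a bond containing an edge determined by the earlier terms. By lemma
\ref{bonds}, the sum of $\prod\gamma^{|\Pi_i|}$ over all such
sequences is at most $2^n$.
\end{proof}

We also need a simple way to absorb rare sets into a Bernoulli set.

\begin{lemma}\label{absorb}
Let $Z$ be a Bernoulli($\theta$) set of edges, $0<\theta\le1/2$. Add
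to it each of the sets $A_1,\dots,A_m$ independently, $A_i$ with
probability $\lambda_i$. If
$\sum_{i:\,e\in A_i}\lambda_i\theta^{-|A_i|}\le1$ for every edge $e$,
then the result is dominated by a Bernoulli($2\theta$) set.
\end{lemma}

\begin{proof}
Take a set which contains edges independently with probabilities
$x_e\ge\theta$, and add to it one set $A$ with probability $\lambda$.
Fix $e\in A$, and condition on the final status of all other edges. If
some edge of $A\setminus\{e\}$ is absent, then $A$ was not added.
Otherwise, $A$ was added with conditional probability
$$
\frac{\lambda}{\lambda+(1-\lambda)\prod_{g\in A\setminus\{e\}}x_g}
\le\lambda\theta^{1-|A|}.
$$
So the new set is dominated by one with independent edges, in which
$x_e$ is raised by $\lambda\theta^{1-|A|}$ for $e\in A$ and is
unchanged elsewhere. Apply this to $A_1,\dots,A_m$ in turn. The total
increase at any edge is at most $\theta$.
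\end{proof}

Let $\xi$ be the set of \emph{closed} edges, those not in $\omega_p$.
Write $t=\sqrt{1-p}$, which we may assume positive. Then $\xi$ is
Bernoulli($t^2$), and our assumption is that $s=32\gamma^{-3}t<1$.

\begin{lemma}\label{hiding}
One can couple $\xi$ with a random removable set $B$ so that
\begin{enumerate}
\item every edge of $\xi\setminus B$ is a bridge of $G-(\xi\cap B)$;
\item given $B$, the set $\xi\cap B$ is dominated by a
Bernoulli($\gamma s$) subset of $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Label each edge independently as closed with probability $t^2$, as a
\emph{decoy} with probability $t$, and as \emph{plain} otherwise. Let
$X$ be the set of closed edges and decoys. For every set of edges $D$,
fix in advance a maximal removable subset $M(D)\subset D$. Let $B$
consist of the edges of $X$ that lie in no knot of $X$, together with
$M(\xi\cap A)$ for each knot $A$ of $X$.

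A bond contained in $B$ would lie in a single knot $A$ of $X$, and
hence in $M(\xi\cap A)$, which is impossible. So $B$ is removable. If
$e\in\xi\setminus B$, then $e$ lies in a knot $A$, and by maximality
it is a bridge of $G-M(\xi\cap A)$. It is then a bridge of the
connected subgraph $G-(\xi\cap B)$ as well. This proves the first
property.

For the second, fix a value of $B$ and let
$$\mathcal K=\{(A,\xi\cap A):A\text{ is a knot of }X\}.$$
The pair $(B,\mathcal K)$ determines all labels, except that an edge
of $B$ outside the knots may be either closed or a decoy. These
choices affect neither $X$, nor $\mathcal K$, nor $B$. So, given
$(B,\mathcal K)$, these edges are closed independently with
probability $t^2/(t+t^2)\le t$.

Suppose that $\mathcal K_0$ is a possible value of $\mathcal K$ for
our $B$, and that $(A,D)\in\mathcal K_0$. We claim that
$\mathcal K_0\setminus\{(A,D)\}$ is possible too. Relabel the edges of
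$A\cap B=M(D)$ as decoys and those of $A\setminus B$ as plain. This
only shrinks $X$. It destroys all the bonds in $A$, since $M(D)$ is
removable, and leaves the other knots intact. The set $B$ is therefore
unchanged, which proves the claim.

We compare the probabilities of these two values edge by edge. An edge
of $A\cap B$ must be closed for the first value, and may be closed or
a decoy for the second. An edge of $A\setminus B$ has a prescribed
label other than plain for the first value, and is plain for the
second. The requirements on all other edges agree. Hence
$$
\frac{\Prob(\mathcal K=\mathcal K_0\mid B)}
{\Prob(\mathcal K=\mathcal K_0\setminus\{(A,D)\}\mid B)}
\le\Big(\frac{t^2}{t+t^2}\Big)^{|A\cap B|}
\Big(\frac t{1-t-t^2}\Big)^{|A\setminus B|}\le(2t)^{|A|}.
$$
So, given $B$ and the status of all other pairs, $(A,D)$ belongs to
$\mathcal K$ with probability at most $(2t)^{|A|}$. Thus, given $B$,
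the family $\mathcal K$ is dominated by one which contains each pair
$(A,D)$, with $A$ a knot and $D\subset A$, independently with
probability $(2t)^{|A|}$.

Put $\theta=\gamma s/2=16\gamma^{-2}t\ge t$. We have shown that, given
$B$, the set $\xi\cap B$ is dominated by the union of a
Bernoulli($\theta$) set and of these independently chosen knots. By
lemma \ref{knots}, for every edge $e$,
$$
\sum_{(A,D):\,e\in A}(2t/\theta)^{|A|}\le
\sum_{n\ge1}(2\gamma^{-2})^n\,2^n\,(2t/\theta)^n=\sum_{n\ge1}2^{-n}=1.
$$
Lemma \ref{absorb} gives the second property.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
Take $B$ from lemma \ref{hiding}. The graph $\omega_p$ is obtained
from $G-(\xi\cap B)$ by deleting bridges. If $a$ and $b$ are connected
in $\omega_p$, then none of these bridges separates them, so none
carries any current from $a$ to $b$. Applying theorem \ref{special}
conditionally on $B$, we get
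\begin{equation}\label{finite}
\Ex\big[R_{\omega_p}(a,b);\,a\lra b\big]\le\Ex R_{G-(\xi\cap B)}(a,b)
\le\frac{R_G(a,b)}{1-s}.
\end{equation}
Also, if $x$ is not connected to $\partial$, then some bond separating
them is closed. Since $t^2\le\gamma$, lemma \ref{bonds} bounds the
probability of this by $\sum t^{2|\Pi|}\le t^2/\gamma\le s$.

Finally, let $G$ be the infinite graph of the theorem. Each $G_n$
satisfies $R_{G_n}(y,\partial)\le R_G(y,\infty)\le K$ for all
$y\in V_n$, so the above applies to it. The events
$\{x\lra V\setminus V_n\}$ decrease to $\{x\lra\infty\}$, which
therefore has probability at least $1-s$. By Kolmogorov's zero-one law
there is a.s.\ an infinite cluster. By (\ref{finite}),
$$
\Ex\big[R_{\omega_p}(x,V\setminus V_n);\,x\lra\infty\big]\le\frac{R_G(x,\infty)}{1-s},
$$
and monotone convergence gives the stated bound. In particular, a.s.\
every vertex of an infinite cluster has finite resistance to infinity
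within its cluster.
\end{proof}

\noindent{\bf Remark:} inequality (\ref{finite}) is a finite version
of theorem \ref{main}. In any finite graph whose effective resistances
are at most $K$, percolation with $p$ close to $1$ nearly preserves,
in expectation, the resistance between any two vertices that stay
connected. The required $p$ does not depend on the size of the graph.

\end{document}
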